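# The sharp logarithmic epiperimetric inequality and $C^2$ regularity of the singular set in the obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the logarithmic epiperimetric inequality of Colombo, Spolaor and Velichkov in its optimal form. For $d\ge4$ the exponent is $\frac{d-3}{d+1}$, and for $d=3$ the power is replaced by a logarithm. We determine the optimal rate of convergence to the blow-up in each intermediate stratum. Although this rate can be logarithmic, we show that near a point of the $k$-th stratum the whole singular set lies in one $k$-dimensional $C^2$ manifold.

## 1. Introduction

Let $d\ge2$. A *solution* in an open set $\Omega\subset\mathbb R^d$ is a function $u\ge0$ with $\Delta u=\chi_{\{u>0\}}$. This is the normalization of [CSV], up to multiplying $u$ by $2$. Put $\mathbb S=\partial B_1$ and
$$W(v)=\int_{B_1}(|\nabla v|^2+2v)-2\int_{\mathbb S}v^2,\qquad \mathcal K=\{\tfrac12y\cdot Ay:\ A=A^T\ge0,\ \operatorname{tr}A=1\}.$$
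The energy $W$ has a constant value $\Theta>0$ on $\mathcal K$.

A free boundary point $x$ belongs to the singular set $\Sigma$ if $u_{x,r}(y)=r^{-2}u(x+ry)$ converges, as $r\to0$, to some $Q_x(y)=\frac12y\cdot A_xy$ in $\mathcal K$. The strata are $\Sigma_k=\{x\in\Sigma:\dim\ker A_x=k\}$.

### Previous results

Caffarelli [C] covered the strata by $C^1$ manifolds. Weiss [W] proved an epiperimetric inequality at singular points for $d=2$. For $d\ge3$, Colombo, Spolaor and Velichkov [CSV] showed that a nonnegative 2-homogeneous $z$ close to $\mathcal K$, with $0\le W(z)-\Theta\le1$, has a competitor $h$ with
$$W(h)\le W(z)-\varepsilon(W(z)-\Theta)^{1+\gamma},\qquad\gamma=\tfrac{d-1}{d+3}.$$
This gives the convergence rate $|\log r|^{-2/(d-1)}$ and a $C^{1,\log}$ covering of the strata. To my knowledge, the later proofs and variants [CSV2, SV, ESV] do not improve $\gamma$.

Figalli and Serra [FS] covered $\Sigma_k$ locally by a $C^{1,1}$ manifold, or by countably many $C^2$ manifolds, after removing a set of dimension at most $k-1$. They also constructed *anomalous* points, where the convergence is slower than any power. Franceschini and Zatoń [FZ] covered $\Sigma$ locally by a $C^\infty$ hypersurface after removing a set of dimension at most $d-2$.

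Without an exceptional set, the best coverings I know for $d\ge3$ are the following.

- For $\Sigma_k$ with $1\le k\le d-2$, the class is $C^{1,\log}$ [CSV, FS].
- For $\Sigma_{d-1}$, the class is $C^{1,1}$. This follows from [FS] and the theorem of Franceschini and Savin excluding Signorini frequencies in $(2,3)$; see [K, §1].

### New results

For $0<t\le1$ set
$$\omega_2(t)=1,\qquad\omega_3(t)=\frac1{1+|\log t|},\qquad\omega_d(t)=t^{\frac{d-3}{d+1}}\quad(d\ge4).$$

**Theorem 1 (sharp epiperimetric inequality).**

(a) There is $\varepsilon=\varepsilon(d)>0$ with the following property. Let $z\in H^1(B_1)$ be nonnegative and 2-homogeneous, with $E:=W(z)-\Theta\in(0,1]$. Then there is a nonnegative $h\in z+H^1_0(B_1)$ with
$$W(h)\le W(z)-\varepsilon E\,\omega_d(E).$$

(b) Let $d\ge3$. There are nonnegative 2-homogeneous functions $z_\rho$, converging in $H^1$ to an element of $\mathcal K$ as $\rho\to0$, with $E_\rho:=W(z_\rho)-\Theta>0$, such that every nonnegative $h\in z_\rho+H^1_0(B_1)$ satisfies
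$$W(h)\ge W(z_\rho)-C(d)E_\rho\,\omega_d(E_\rho).$$

Part (a) needs no closeness to $\mathcal K$. Next, for a small dimensional constant $\alpha>0$, set
$$\delta_1(r)=r^\alpha,\qquad\delta_2(r)=\exp\big(-\alpha\sqrt{|\log r|}\big),\qquad\delta_m(r)=|\log r|^{-\frac2{m-2}}\quad(m\ge3).$$

**Theorem 2 (sharp rates).** Let $u$ be a solution, $1\le k\le d-1$ and $m=d-k$.

(a) For small $r$, locally uniformly in $x\in\Sigma_k$, we have $\|u_{x,r}-Q_x\|_{L^\infty(B_1)}\le C\delta_m(r)$.

(b) Let $m\ge2$ and $x\in\Sigma_k$. Either $\|u_{x,r}-Q_x\|_{L^\infty(B_1)}=O(r)$, or for all small $r$
$$\|u_{x,r}-Q_x\|_{L^\infty(B_1)}\ge\begin{cases}\exp\big(-C\sqrt{|\log r|}\big),&m=2,\\ c\,|\log r|^{-2/(m-2)},&m\ge3.\end{cases}$$
The second alternative occurs for every $d$ and every $2\le m\le d-1$.

We write $C^{2,\sigma}$ for $C^2$ with second derivatives having modulus of continuity $C\sigma$.

**Theorem 3 ($C^2$ covering).** Let $u$ be a solution, $x_0\in\Sigma_k$, $1\le k\le d-1$ and $m=d-k$. There is a neighbourhood $\mathcal U$ of $x_0$ such that:

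(a) the whole set $\Sigma\cap\mathcal U$ lies in a $k$-dimensional $C^{2,\sigma}$ manifold with $\sigma=\delta_{d-1}^{1/2}$;

(b) the set $\Sigma_k\cap\mathcal U$ lies in a $k$-dimensional $C^{2,\sigma}$ manifold with $\sigma=\delta_m$. In particular, $\Sigma_{d-1}$ lies locally in a $C^{2,\alpha}$ hypersurface.

Novelty is claimed only for $d\ge3$, and the case $m=1$ of Theorem 2(a) is in [FS]. I do not claim that the moduli in Theorem 3 are optimal.

Earlier covering theorems use a Taylor expansion of $u$, which by Theorem 2(b) cannot be improved in general. We instead compare $u$ with its own reflections. The difference has a cubic expansion at every singular point, including the anomalous ones.

The Fourier decomposition in §3, and the suggestion that capacity is the obstruction, come from [CSV]. The use of Monneau's formula with all elements of $\mathcal K$, and of axially symmetric examples, follows [FS]. An expansion of the odd part at certain points of the top stratum appears in [K]. Related extinction rates for the Stefan problem are studied in [FRT].

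## 2. Standard facts

We use the following results from [C, M, W, PSU].

Solutions are $C^{1,1}_{\rm loc}$, minimize $\int(|\nabla v|^2+2v)$ among nonnegative functions with the same boundary values, and obey the comparison principle. If $u(x)>0$, then $\sup_{B_r(x)}u\ge r^2/(2d)$. The set $\Sigma$ is relatively closed, $x\mapsto Q_x$ is continuous on it, and $u_{x,r}\to Q_x$ in $C^1_{\rm loc}$. The 2-homogeneous solutions are $0$, the half-space solutions (which have $W=\Theta/2$), and the elements of $\mathcal K$.

Let $w$ be the difference of two solutions. Wherever $\Delta w\ne0$, the function $w$ is nonzero and has the sign of $\Delta w$. Kato's inequality therefore gives $\Delta|w|\ge|\Delta w|$. By subharmonicity and Caccioppoli's inequality,
$$\|w\|_{L^\infty(B_{3/4})}+\|\nabla w\|_{L^2(B_{3/4})}\le C\|w\|_{L^2(\mathbb S)}.\tag{2.1}$$

For any quadratic form $P$ with $\Delta P=1$, integration by parts gives
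$$W(P+v)=\Theta+\int_{B_1}|\nabla v|^2-2\int_{\mathbb S}v^2.\tag{2.2}$$

Fix $x\in\Sigma$ and write $u_r=u_{x,r}$. Let $z_r$ be the 2-homogeneous extension of $u_r|_{\mathbb S}$, and put $e(r)=W(u_r)-\Theta$. Then $e(0+)=0$, and the formulas of Weiss and Monneau read
$$re'(r)\ge(d+2)\big(W(z_r)-W(u_r)\big)\ge0,\tag{2.3}$$
$$\frac r2\frac d{dr}\|u_r-Q\|^2_{L^2(\mathbb S)}=e(r)+\int_{B_1\cap\{u_r=0\}}Q\ \ge0\qquad\text{for all }Q\in\mathcal K.\tag{2.4}$$

## 3. The epiperimetric inequality

Let $z\in H^1(B_1)$ be nonnegative and 2-homogeneous. Let $h$ be the solution in $B_1$ with the same trace, and let $\Lambda=\{h=0\}$. Let $P$ be the unique quadratic form with $\Delta P=1$ such that $\varphi=(z-P)|_{\mathbb S}$ is orthogonal to the spherical harmonics of degree two. Set
$$E=W(z)-\Theta,\quad D=W(z)-W(h),\quad N=\|\varphi\|_{H^1(\mathbb S)},\quad\beta=\max_{\mathbb S}(-P)_+.$$
Write $\mathfrak B(\varphi,\psi)=\int_{\mathbb S}(\nabla\varphi\cdot\nabla\psi-2d\varphi\psi)$. By (2.2),
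$$E=\mathfrak B(\varphi,\varphi)/(d+2)\le N^2.$$
Constants in this section are dimensional.

**Lemma 4.** There is $\tau_0>0$ such that, if $\|z-Q\|_{L^2(\mathbb S)}\le\tau_0$ for some $Q\in\mathcal K$, then
$$N^2\le C(|E|+D),\qquad N^2\le C\big(D+\beta\min\{D^{1/2},|\Lambda|\}\big).$$

*Proof.* Expanding the energy around $h$ gives
$$D=\int_{B_1}|\nabla(z-h)|^2+2\int_\Lambda z.$$
Fix $0\le\eta\in C_c^\infty((\frac14,\frac34))$ with $\int\eta(r)r^{d-1}dr=1$, and define
$$\nu(\theta)=\int\chi_\Lambda(r\theta)\eta(r)r^{d-1}dr\in[0,1],\qquad M=\int_{\mathbb S}\nu\le C|\Lambda|.$$
For $\psi\in H^1(\mathbb S)$ and $\tilde\psi(r\theta)=\eta(r)\psi(\theta)$, we have
$$\int\nabla(z-P)\cdot\nabla\tilde\psi=\mathfrak B(\varphi,\psi),\qquad\int\nabla(h-P)\cdot\nabla\tilde\psi=\int_{\mathbb S}\nu\psi.$$
Hence, without any closeness assumption,
$$\Big|\mathfrak B(\varphi,\psi)-\int_{\mathbb S}\nu\psi\Big|\le CD^{1/2}\|\psi\|_{H^1(\mathbb S)},\qquad\int_{\mathbb S}\nu z\le CD.\tag{3.1}$$

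By (2.1) applied to $h-Q$, we have $Q\le C\tau_0\le\frac1{4d}$ wherever $\nu>0$. The function $\psi=\frac1{2d}-Q$ is a spherical harmonic of degree two, so $\mathfrak B(\varphi,\psi)=0$. Thus (3.1) gives $M\le CD^{1/2}$.

Testing (3.1) with harmonics of degrees $0$ and $1$ now shows that these components of $\varphi$ are $O(D^{1/2})$. The form $\mathfrak B$ is $H^1$-coercive on the degrees at least $3$. Therefore
$$N^2\le C\,\mathfrak B(\varphi,\varphi)+C'D,$$
which gives the first estimate.

Taking $\psi=\varphi=z-P$ in (3.1) gives $\mathfrak B(\varphi,\varphi)\le CD^{1/2}N+CD+\beta M$. Young's inequality yields $N^2\le C(D+\beta M)$, and the second estimate follows. ∎

For $0<t\le\frac12$ put
$$\kappa_1(t)=1,\qquad\kappa_2(t)=1/|\log t|,\qquad\kappa_m(t)=t^{(m-2)/2}\quad(m\ge3).$$
Up to constants, $\kappa_m(t)$ is the $H^1(\mathbb R^m)$-capacity of a cube of side $\sqrt t$.

**Lemma 5.** Suppose that $\beta>0$ and that $P\le\beta/4$ on a rectangular box $R\subset B_{1/4}$ with sides $s_1,\dots,s_d$. If $s_1,\dots,s_m\ge c_0\sqrt t$, then
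$$N^2\ge c(d,c_0)\,\beta^2\kappa_m(t)\,s_{m+1}\cdots s_d.$$

*Proof.* Let $\theta_0$ minimize $P$ on $\mathbb S$. Then $\nabla P(\theta_0)=-2\beta\theta_0$, so for $\xi\in R$,
$$P(\theta_0+\xi)=-\beta-2\beta\,\theta_0\cdot\xi+P(\xi)\le-\beta/4.$$
Extend $z$ homogeneously to $\mathbb R^d$. Since $z\ge0$, we have $z-P\ge\beta/4$ on $\theta_0+R$.

Multiply $z-P$ by a fixed cutoff equal to $1$ on $B_2$. The product has $H^1(\mathbb R^d)$ norm at most $CN$. Apply the capacity bound on almost every $m$-plane that is parallel to the first $m$ sides and meets $\theta_0+R$. Then integrate over the remaining variables. ∎

*Proof of Theorem 1(a).* Suppose first that $z$ is within $\tau_0$ of some $Q\in\mathcal K$ in $L^2(\mathbb S)$. The form $P-Q$ is the degree-two component of $z-Q$. So $P$ has bounded coefficients and, after decreasing $\tau_0$, $\beta\le\frac12$.

If $\beta\le N$, Lemma 4 gives $D\ge cN^2\ge cE$, which suffices.

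If $\beta>N$, Lemma 4 gives $D\ge cN^4/\beta^2$. Take a box centred at $0$, with one side of length $\frac14$ parallel to $\theta_0$ and the others of length $c\sqrt\beta$. On this box $P\le\beta/4$, so Lemma 5 gives
$$N^2\ge c\beta^2\kappa_{d-1}(\beta).$$
This implies $N^2/\beta^2\ge c\,\omega_d(N^2)$. Indeed, for $d=2$ this is immediate, for $d=3$ we use $|\log\beta|\le|\log N|$, and for $d\ge4$ the inequality says $\beta\le CN^{4/(d+1)}$. Since $E\le N^2<1$,
$$D\ge cN^2\omega_d(N^2)\ge cE\,\omega_d(E).$$

It remains to show that $D\ge c$ when $E\ge0$ and $\operatorname{dist}_{L^2(\mathbb S)}(z,\mathcal K)\ge\tau_0$. Suppose instead that $D_n\to0$ along a sequence $z_n$ of such functions.

Along a subsequence, $\nu_n\to\nu$ weakly-$*$ in $L^\infty(\mathbb S)$, hence strongly in $H^{-1}(\mathbb S)$. The operator $-\Delta_{\mathbb S}-2d$ is invertible on the complement of the degree-two harmonics. So (3.1) shows that $\varphi_n$ converges in $H^1(\mathbb S)$.

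Since $z_n\ge0$ and $\int_{\mathbb S}z_n=\int_{\mathbb S}\varphi_n+|\mathbb S|/(2d)$, the $z_n$ are bounded in $L^1(\mathbb S)$. Hence the $P_n$ are bounded, and a further subsequence satisfies $z_n\to z$ in $H^1$.

By (3.1), $\Delta z=1-\nu(y/|y|)$ and $\nu z=0$. Thus $z\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and $\Delta z=0$ a.e. on $\{z=0\}$. So $z$ is a homogeneous solution with $W(z)\ge\Theta$. Therefore $z\in\mathcal K$, a contradiction. ∎

## 4. Optimality: proof of Theorem 1(b)

Let $s\in[0,\pi/2]$ be the distance on $\mathbb S$ to the nearer pole of the $y_d$-axis. Put
$$\mu(s)=\sin^{d-2}s,\qquad\mathcal Lf=\mu^{-1}(\mu f')'+2df,$$
so that $\Delta(|y|^2f(s))=\mathcal Lf$ for $0<s<\pi/2$.

The function $Y=\cos^2s-\frac1d$ solves $\mathcal LY=0$. Let $Z$ solve $\mathcal LZ=0$ with $Z(\pi/2)=0$ and $Z'(\pi/2)=d$. Then $\mu(YZ'-ZY')=-1$. Hence on some interval $(0,s_0]$ we have $Y>0$, the ratio $Z/Y$ is decreasing, $|Z'|\le C/\mu$, and
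$$Z\asymp s^{3-d}\quad(d\ge4),\qquad Z\asymp|\log s|\quad(d=3).$$

Define $f_\rho=0$ on $[0,\rho]$ and
$$f_\rho(s)=\int_\rho^s\mu(t)\big(Z(t)Y(s)-Y(t)Z(s)\big)\,dt\qquad(s\ge\rho).$$
Then $\mathcal Lf_\rho=1$ for $s>\rho$, and $f_\rho(\rho)=f_\rho'(\rho)=0$. Also $f_0=\sin^2s/(2(d-1))$, because both sides solve $\mathcal Lf=1$ and tend to $0$ at $s=0$. For $s\ge\rho$,
$$f_\rho-f_0=Z\int_0^\rho\mu Y-Y\int_0^\rho\mu Z.\tag{4.1}$$

It follows that $z_\rho=|y|^2f_\rho(s)$ converges to $z_0\in\mathcal K$ uniformly and in $H^1$. For small $\rho$ it is nonnegative: on $(\rho,s_0]$ because $Z/Y$ decreases, and on $[s_0,\pi/2]$ by uniform convergence. By (4.1),
$$j_\rho:=f_\rho'(\pi/2)=d\int_0^\rho\mu Y\asymp\rho^{d-1}.$$

We have $W(z_\rho)=c_d\int_\rho^{\pi/2}(f_\rho'^2-2df_\rho^2+2f_\rho)\mu\,ds$ with $c_d>0$. Differentiating and integrating by parts gives
$$\frac d{d\rho}W(z_\rho)=2c_d\,j_\rho\,\partial_\rho f_\rho(\pi/2)=\frac{2c_d}d\,j_\rho\,\mu(\rho)Z(\rho).$$
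So $E_\rho\asymp\rho^{d+1}$ for $d\ge4$, and $E_\rho\asymp\rho^4|\log\rho|$ for $d=3$. In both cases
$$E_\rho\,\omega_d(E_\rho)\asymp\rho^{2d-2}\asymp j_\rho^2.$$

Finally, in the sense of distributions,
$$1-\Delta z_\rho=\chi_{\{z_\rho=0\}}+2j_\rho|y|\,\mathcal H^{d-1}|_{\{y_d=0\}}.$$
If $h=z_\rho+v\ge0$ with $v\in H^1_0(B_1)$, the trace inequality gives
$$W(h)-W(z_\rho)=\int_{B_1}|\nabla v|^2+2\int_{\{z_\rho=0\}}h+4j_\rho\int_{\{y_d=0\}}|y|\,v\ \ge-Cj_\rho^2.\qquad∎$$

## 5. Rates of convergence

For $x\in\Sigma$ define the nondecreasing functions
$$a(r)=\|u_{x,r}-Q_x\|_{L^2(\mathbb S)},\qquad b(r)=\big(a(r)^2+e(r)\big)^{1/2}.$$
Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $A_x$, and set
$$\rho_i(t)=\min\{1,\sqrt{t/\lambda_i}\},\qquad V(t)=\rho_1(t)\cdots\rho_d(t),$$
with $\rho_i=1$ if $\lambda_i=0$. For $t\le1$ we have $\rho_i(t)\ge\sqrt t$ and $\rho_1(t)\le\sqrt{dt}$. We add a subscript $x$ when needed.

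**Proposition 6.** Let $m=\min\{\operatorname{rank}A_x,d-1\}$. There are dimensional constants $b_0,c>0$ such that, whenever $0<b(r)\le b_0$,
$$rb'\ge c\,b\,\kappa_m(b)\qquad\text{and}\qquad rb'\ge c\,b^{1/2}V(b).$$

*Proof.* Apply §3 with $z=z_r$. Then $h=u_r$ and $E=e+D$. By (2.3), (2.4) and Lemma 4,
$$r(b^2)'\ge2e+(d+2)D\ge c(e+N^2).$$
It therefore suffices to prove
$$e+N^2\ge cb^2\max\{\kappa_m(b),\ \rho_2(b)\cdots\rho_d(b)\}.\tag{5.1}$$
The maximum is bounded. So we may assume $e+N^2\le\tau^2b^2$ for a small dimensional $\tau$. In particular $a\ge b/2$.

By (2.4), $\|Q_x-Q\|_{L^2(\mathbb S)}\le\|u_r-Q\|_{L^2(\mathbb S)}$ for every $Q\in\mathcal K$. Choose $Q=(P+\beta|y|^2)/(1+2d\beta)\in\mathcal K$. Then
$$a\le2\|u_r-Q\|_{L^2(\mathbb S)}\le2N+C\beta.$$
Hence $\beta\ge cb$.

On the other hand, $|P(y)-Q_x(y)|\le Cb|y|^2$. So, in an eigenbasis of $A_x$, we have $P\le\beta/4$ on the box $\{|y_i|\le c_0\rho_i(b)\}$, for a small dimensional $c_0$. Since $P$ takes negative values, we also have $\lambda_d\le Cb$. Consequently $\rho_{m+1}(b)\cdots\rho_d(b)\ge c$, even when $A_x$ has full rank.

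Lemma 5, applied with $m$ and then with $1$ in place of $m$, gives (5.1). ∎

*Proof of Theorem 2(a).* By Dini's theorem, $b_x(r)\to0$ uniformly on compact subsets of $\Sigma$. Integrating Proposition 6 gives, uniformly on such sets and for small $r$,
$$b_x(r)\le C\delta_m(r),\qquad\int_0^rV_x(b_x(s))\frac{ds}s\le Cb_x(r)^{1/2}.\tag{5.2}$$
We fix $\alpha\in(0,\frac12]$ so small that even $b_x\le C\delta_m^2$ holds when $m\le2$. By (2.1),
$$\|u_{x,r}-Q_x\|_{L^\infty(B_1)}+\|\nabla(u_{x,r}-Q_x)\|_{L^2(B_1)}\le Ca_x(2r)\le Cb_x(2r).\tag{5.3}$$
This proves the claim. ∎

*Proof of Theorem 2(b).* Write $v_r=u_r-Q_x$. If $a(r)=0$ for some $r$, then $u$ is quadratic near $x$ and the first alternative holds. So assume $a>0$.

By (2.2), the Almgren frequency of $v_r$ on $B_1$ is $2+e/a^2$. We use the following result of [FS, §2], valid for $m\ge2$:

> As $r\to0$, the frequency tends to an integer $\lambda_*\ge2$. Every sequence $r_j\to0$ has a subsequence along which $v_{r_j}/a(r_j)$ converges weakly in $H^1(B_1)$ to a nonzero homogeneous harmonic polynomial of degree $\lambda_*$. The frequency is nondecreasing in $r$.

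If $\lambda_*\ge3$, then $e\ge a^2$. Now (2.4) gives $ra'\ge a$, so $a=O(r)$. By (5.3) the first alternative holds.

Assume from now on that $\lambda_*=2$, so that $e/a^2\to0$. Constants may depend on $u$ and $x$.

*Step 1: the contact set.* The quoted result and compactness of the trace on $\partial B_{1/2}$ give $a(2r)\le Ca(r)$ for small $r$. Hence $|v_r|\le Ca(r)$ in $B_2$.

On $\Lambda_r=B_1\cap\{u_r=0\}$ we therefore have $Q_x\le Ca$ and $|y^\perp|\le\varrho:=C\sqrt a$, where $y^\perp$ is the component normal to $\ker A_x$. We claim that
$$|\Lambda_r|\le Ca\,\kappa_m(a).\tag{5.4}$$
For $m\ge3$ this is the volume of the tube. For $m=2$, take $0\le\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and set
$$\zeta=\chi\min\Big\{1,\frac{\log(2/|y^\perp|)}{\log(2/\varrho)}\Big\}.$$
The measure $\Delta\zeta$ has total variation at most $C/|\log a|$. Since $\Delta v_r=-\chi_{\{u_r=0\}}$, we get $|\Lambda_r|\le-\int v_r\Delta\zeta\le Ca/|\log a|$.

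*Step 2: a reverse differential inequality.* By (2.4) and (5.4),
$$raa'\le e+Ca^2\kappa_m(a).\tag{5.5}$$
In particular $ra'/a\to0$. Lemma 4, the bound $\beta\le Ca$, (5.4) and (2.3) give
$$e\le E\le N^2\le C_1re'+C_1a^2\kappa_m(a).$$

Let $g=e/(a^2\kappa_m(a))$. Wherever $g\ge2C_1$, we have $re'/e\ge1/(2C_1)$. For small $r$ it follows that, at such radii,
$$\frac{rg'}g\ge\frac1{2C_1}-C\frac{ra'}a>0.$$
Hence $g$ stays bounded as $r\to0$. Now (5.5) gives $ra'\le Ca\,\kappa_m(a)$, and integration yields the lower bounds.

*Step 3: examples* (compare the appendix of [FS]). By adding dummy variables, it suffices to treat $d=m+1$. In the cylinder $\{(y,t)\in\mathbb R^m\times\mathbb R:|y|<1,\ |t|<1\}$, let $u^\tau$ be the solution with boundary values $\tau(1-t^2)$, where $\tau\ge0$. It is radial in $y$ and even in $t$.

For $0<s<1$, comparison in $\{s<t<1\}$ gives $u^\tau(y,t)\le u^\tau(y,2s-t)$. Hence $t\,\partial_tu^\tau\le0$.

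We have $u^0=0$, $|u^\tau-u^{\tau'}|\le|\tau-\tau'|$, and $u^\tau(0)>0$ for large $\tau$. Let $u=u^\tau$ for the largest $\tau$ with $u^\tau(0)=0$. If $u$ vanished near $0$, nondegeneracy would contradict the maximality of $\tau$. So $0$ is a free boundary point. By symmetry it is singular, and $t\,\partial_tu\le0$ forces $Q_0=|y|^2/(2m)$.

If $u=Q_0$ near $0$, analytic continuation in the connected set $\{y\ne0\}$ would give $u=Q_0$ in the whole cylinder. This contradicts the boundary values. So the result quoted above yields a nonzero harmonic polynomial $q$ of degree $\lambda_*$, radial in $y$, with $t\,\partial_tq\le0$.

If $\lambda_*\ge3$, then $\partial_tq$ is orthogonal to $t$ on $\mathbb S$, and hence $\partial_tq=0$. Then $q$ is a radial homogeneous harmonic polynomial in $y$ of positive degree, which is impossible. Thus $\lambda_*=2$. ∎

## 6. The odd part has a cubic expansion

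Fix $x_0\in\Sigma_k$, $m=d-k$, and a small neighbourhood $\mathcal U$ of $x_0$. We prove both parts of Theorem 3 together, by taking
$$(\Sigma',\sigma)=(\Sigma\cap\mathcal U,\ \delta_{d-1}^{1/2})\qquad\text{or}\qquad(\Sigma',\sigma)=(\Sigma_k\cap\mathcal U,\ \delta_m).$$
From now on, constants may depend on $u$ and $x_0$. They are uniform on $\Sigma'$ and do not increase when $\mathcal U$ shrinks.

Near $0$, the function $\sigma$ is increasing and concave, and $\sigma(r)/\sqrt r$ is nonincreasing. For $x\in\Sigma'$ and small $r$,
$$b_x(r)+\int_0^rV_x(b_x(s))\frac{ds}s\le C\sigma(r).\tag{6.1}$$
This follows directly from (5.2), except in the second case with $m\ge3$. There we use $V_x(b_x(s))\le Cb_x(s)^{m/2}\le C|\log s|^{-m/(m-2)}$.

Write $\langle f\rangle_r$ for the average of $f$ over $B_r$.

**Lemma 7.** Let $n\ge3$ and let $g$ be $L$-Lipschitz in $B_{2R_0}\subset\mathbb R^n$. Assume that $|g|$ is subharmonic, that $\Delta g\in L^1_{\rm loc}$, and that $g^*(r):=\sup_{B_r}|g|=o(r)$. Assume also that, for $r\le R_0$,
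$$\int_{B_r}|\Delta g|\le\epsilon(r)r^{n-2}g^*(2r),\qquad\epsilon\ge0,\qquad\sum_{j\ge0}\epsilon(2^{-j}r)\le L\sigma(r).$$
Then there is a quadratic form $p$, with coefficients bounded by $C$, such that
$$\langle|g-p|\rangle_r\le Cr^2\sigma(r)\qquad(r\le R_1).$$
The constants $C,R_1>0$ depend only on $n,L,R_0,\sigma$.

*Proof.* Let $\Gamma$ be the fundamental solution of $\Delta$. For $l=1,2$, let $K_l(X,Y)$ be $\Gamma(X-Y)$ minus its Taylor polynomial of degree $l$ in $X$ at $0$. This polynomial is harmonic in $X$. Treating $|Y|\ge2r$ and $|Y|<2r$ separately gives
$$\langle|K_l(\cdot,Y)|\rangle_r\le C|Y|^{2-n}\min\{(r/|Y|)^l,(r/|Y|)^{l+1}\}.$$

Fix $R\le R_0$, to be chosen. Put $r_j=2^{-j}R$ and $J_l=\int_{B_R}K_l(\cdot,Y)\Delta g(Y)\,dY$. Then
$$\langle|J_l|\rangle_r\le C_n\sum_j\epsilon(r_j)\,g^*(2r_j)\min\{(r/r_j)^l,(r/r_j)^{l+1}\}.\tag{6.2}$$
Whenever this sum is finite, $J_l$ is well defined in $L^1(B_R)$ and $g-J_l$ is harmonic in $B_R$.

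Since $g^*(s)\le Ls$, the sum for $l=1$ is at most $Cr$. It is $o(r)$ by dominated convergence. So $g-J_1$ vanishes at $0$ together with its gradient, and $|g-J_1|\le C_R|X|^2$ in $B_{R/2}$.

For $\tau>0$ consider the finite number
$$M_\tau=\sup_{0<s\le2R}\frac{g^*(s)}{s^2+\tau s}.$$
For $r\le R/2$, subharmonicity and (6.2) give
$$g^*(r/2)\le2^n\langle|g|\rangle_r\le C_Rr^2+C_nL\sigma(R)M_\tau(r^2+\tau r).$$
For $s\ge R/4$, the Lipschitz bound gives $g^*(s)\le C_Rs^2$. Hence $M_\tau\le C_R+C_nL\sigma(R)M_\tau$. Choose $R$ so that the last coefficient is at most $\frac12$, and let $\tau\to0$. We obtain $g^*(s)\le Cs^2$.

Now (6.2) with $l=2$ gives
$$\langle|J_2|\rangle_r\le Cr^2\sum_j\epsilon(r_j)\min\{1,r/r_j\}\le Cr^2\sigma(r).$$
For the terms with $r_j>r$ we used $\epsilon(r_j)\le L\sigma(r)\sqrt{r_j/r}$.

The harmonic function $g-J_2$ satisfies $\langle|g-J_2|\rangle_r\le Cr^2$ for $r\le R$. It therefore equals $p+O(|X|^3)$ for a quadratic form $p$, with uniform bounds. Since $r\le C\sigma(r)$, the lemma follows. ∎

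For $x\in\Sigma'$, the $m$ largest eigenvalues of $A_x$ are bounded below, and the others tend to $0$ as $x\to x_0$. Let $\Pi_x$ be the spectral projection for the $m$ largest eigenvalues. Put
$$\Pi_x^\perp=I-\Pi_x,\qquad S_x=I-2\Pi_x.$$

**Proposition 8.** For each $x\in\Sigma'$ there is a homogeneous cubic polynomial $q_x$, with uniformly bounded coefficients, such that for small $r$
$$\big\|u_{x,r}-u_{x,r}\circ S_x-2rq_x\big\|_{L^{1/3}(B_1)}\le Cr\sigma(r).$$
Here $\|f\|_{L^{1/3}}=(\int|f|^{1/3})^3$.

*Proof.* Take $x=0$ and use an eigenbasis of $A_x$. Fix $j\le m$. Let $R_j$ be the reflection $y_j\mapsto-y_j$, and put $w=u-u\circ R_j$.

The function $w$ is $C^{1,1}$ and odd in $y_j$. Also $\nabla w=o(|y|)$, because $Q_x\circ R_j=Q_x$. Hence $w/y_j$ is uniformly Lipschitz and is $o(|y|)$.

Replace the variable $y_j$ by a vector $\hat y\in\mathbb R^3$, and define
$$g=(w/y_j)\big|_{y_j=|\hat y|}$$
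near the origin of $\mathbb R^n$, where $n=d+2$. For $\hat y\ne0$ we have $\Delta g=(\Delta w)/|\hat y|$. The right side is locally integrable. The identity extends across $\{\hat y=0\}$, because this set has codimension three and $g$ is Lipschitz. As $w$ is a difference of two solutions, Kato's inequality gives
$$\Delta|g|\ge|\Delta g|.$$

Let $b=b_x(2r)$. If $b=0$, then $g=0$ in $B_r$, so assume $b>0$. By (5.3), both $u$ and $u\circ R_j$ are positive in $B_r\cap\{Q_x>Cbr^2\}$. Thus, within $B_r$, the function $\Delta g$ vanishes outside the set where $|y_i|\le Cr\rho_i(b)$ for all $i$, reading $|y_j|$ as $|\hat y|$.

Choose a product cutoff $0\le\zeta\in C_c^\infty(B_{2r})$ equal to $1$ on the part of this set inside $B_r$. Since $\rho_i(b)\ge\sqrt b$ for all $i$, and $\rho_j(b)^2\le Cb$, we can arrange that
$$|\Delta\zeta|\le\frac C{br^2},\qquad|\operatorname{supp}\zeta|\le Cr^n\rho_j(b)^2V_x(b)\le Cr^nb\,V_x(b).$$
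Therefore
$$\int_{B_r}|\Delta g|\le\int|g|\,\Delta\zeta\le CV_x(b_x(2r))\,r^{n-2}g^*(2r).$$
The function $\epsilon(r)=CV_x(b_x(2r))$ is nondecreasing. So (6.1) shows that Lemma 7 applies, with uniform constants.

Averaging over rotations of $\hat y$, we may assume that the resulting $p$ is a polynomial in $|\hat y|^2=y_j^2$ and the other variables. Back in $\mathbb R^d$, the conclusion of Lemma 7 reads
$$\int_{B_r}|w-y_jp|\,|y_j|\,dy\le Cr^{d+4}\sigma(r).$$
Hölder's inequality and $\int_{B_r}|y_j|^{-1/2}\le Cr^{d-1/2}$ give
$$\int_{B_r}|w-y_jp|^{1/3}\le Cr^{d+1}\sigma(r)^{1/3}.$$
Finally,
$$u-u\circ S_x=\sum_{j=1}^m(u-u\circ R_j)\circ R_1\cdots R_{j-1}.$$
Summing the $m$ estimates and rescaling proves the proposition. ∎

## 7. Proof of Theorem 3

We attach a smooth $k$-dimensional surface to each $x\in\Sigma'$. We then show that these surfaces are compatible to second order.

On the finite-dimensional space of polynomial maps $F:\mathbb R^d\to\mathbb R^d$ of degree at most two, define
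$$(T_xF)(Y)=(A_x\Pi_x+\Pi_x^\perp)F(Y)-DF(Y)\,A_x\Pi_x^\perp Y.$$
The operator $T_{x_0}$ is multiplication by a positive definite matrix. Hence the $T_x$ are uniformly invertible if $\mathcal U$ is small.

The operator $T_x$ preserves the subspace of homogeneous quadratic maps with values in the range of $\Pi_x$. So there is a uniformly bounded map $H_x$ in this subspace with
$$(T_xH_x)(Y)=-\Pi_x\nabla q_x(\Pi_x^\perp Y).$$
The surface attached to $x$ is the zero set of
$$\Psi_x(y)=\Pi_x(y-x)-H_x(y-x).$$

**Lemma 9.** Let $x,x'\in\Sigma'$ and $r=|x-x'|>0$. If $y\in B_{4r}(x)$ and $\Psi_x(y)=0$, then
$$|\Psi_{x'}(y)|\le Cr^2\sigma(r).$$

*Proof.* Take $x=0$, and write $\theta=x'/r$ and $\sigma=\sigma(r)$. Objects attached to $x$ carry no subscript, and those attached to $x'$ carry a prime. For polynomials, $O(\cdot)$ refers to the coefficients. Matrices carry the Frobenius norm.

*Step 1: rough bounds.* By (5.3) and (6.1), both $Q$ and $Q'(\cdot-\theta)$ are within $C\sigma$ of $u_r$ on $B_2$. Hence $|A-A'|+|A'\theta|\le C\sigma$. The spectral gap then gives
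$$\eta:=|\Pi-\Pi'|+|\Pi'\theta|\le C\sigma,\qquad\|T-T'\|\le C\sigma.$$

*Step 2: comparison of the two reflections.* In the rescaled variable $Y=y/r$, the reflection attached to $x'$ is
$$\tilde SY=Y-2\Pi'(Y-\theta)=SY+2\ell(Y),\qquad\ell(Y):=(\Pi-\Pi')Y+\Pi'\theta.$$
Apply Proposition 8 at $x$ with radius $r$ and at $x'$ with radius $2r$. Subtracting gives
$$\big\|u_r\circ\tilde S-u_r\circ S-2r\big(q-q'(\cdot-\theta)\big)\big\|_{L^{1/3}(B_1)}\le Cr\sigma.$$

For $0\le t\le1$, the affine maps $S+2t\ell$ send $B_1$ into $B_2$ and have Jacobian of modulus at least $\frac12$. So $v=u_r-Q$ satisfies
$$\|v\circ\tilde S-v\circ S\|_{L^1(B_1)}\le C\eta\|\nabla v\|_{L^1(B_2)}\le C\eta\sigma.$$
Moreover, $Q(\tilde SY)-Q(SY)=2ASY\cdot\ell(Y)+O(\eta^2)$.

On polynomials of degree at most three, the $L^{1/3}(B_1)$ quasi-norm controls the coefficients. Hence
$$-ASY\cdot\ell(Y)+rq(Y)-rq'(Y-\theta)=O((r+\eta)\sigma).$$
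Apply $\Pi\nabla$ to this relation and evaluate at $\Pi^\perp Y$. The first term becomes
$$A\Pi\,\ell(\Pi^\perp Y)-\Pi(\Pi-\Pi')A\Pi^\perp Y=(TF)(Y),\qquad F(Y):=\Pi\,\ell(\Pi^\perp Y).$$
Therefore
$$T(F-rH)(Y)-r\,\Pi\nabla q'(\Pi^\perp Y-\theta)=O((r+\eta)\sigma).\tag{7.1}$$

*Step 3: the bound $\eta\le Cr$.* We have $\ell(\Pi^\perp Y)=-\Pi'\Pi^\perp Y+\Pi'\theta$. Since $\Pi$ and $\Pi'$ have equal rank, $|\Pi-\Pi'|^2=2|\Pi'\Pi^\perp|^2$. So the norm of the affine map $\ell\circ\Pi^\perp$ is comparable to $\eta$.

This map takes values in the range of $\Pi'$, so $F=\ell\circ\Pi^\perp+O(\eta^2)$. By (7.1) and the invertibility of $T$, we get $\eta\le C(r+\eta\sigma)$. As $\sigma$ is small, $\eta\le Cr$.

*Step 4: conclusion.* By Step 1,
$$\begin{aligned}\Pi\nabla q'(\Pi^\perp Y-\theta)&=\Pi'\nabla q'\big(\Pi'^\perp(Y-\theta)\big)+O(\sigma)\\&=-(T'H')(Y-\theta)+O(\sigma)\\&=-T[H'(\cdot-\theta)](Y)+O(\sigma).\end{aligned}$$
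The last line uses $|A'\Pi'^\perp\theta|+\|T-T'\|\le C\sigma$. Substituting in (7.1) and inverting $T$ gives
$$F-rH+rH'(\cdot-\theta)=O(r\sigma).$$

Suppose that $|Y|\le4$ and $\Psi_x(rY)=0$. Then $\Pi Y=rH(Y)=O(r)$, so $\ell(Y)=F(Y)+O(r^2)$. Consequently
$$r^{-1}(\Psi_x-\Psi_{x'})(rY)=\ell(Y)-rH(Y)+rH'(Y-\theta)=O(r\sigma).\qquad∎$$

*End of the proof of Theorem 3.* Write $y=(\bar y,\tilde y)\in\ker A_{x_0}\times(\ker A_{x_0})^\perp$.

The map $\Psi_x$ takes values in the range of $\Pi_x$, on which $\Pi_{x_0}$ is injective. Also $\Psi_x(x)=0$, the differential $D\Psi_x(x)=\Pi_x$ is close to $\Pi_{x_0}$, and $D^2\Psi_x$ is uniformly bounded.

Apply the implicit function theorem to $\Pi_{x_0}\Psi_x$. In a fixed neighbourhood of $x_0$, the set $\{\Psi_x=0\}$ is a graph $\tilde y=f_x(\bar y)$, with
$$f_x(\bar x)=\tilde x,\qquad|Df_x|\le1,\qquad\|f_x\|_{C^3}\le C,\qquad|\tilde y-f_x(\bar y)|\le C|\Psi_x(y)|.$$

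Let $x,x'\in\Sigma'$ and $r=|x-x'|$. Step 1 above gives $|\Pi_{x_0}\theta|\le\frac12$, so $r/2\le|\bar x-\bar x'|\le r$. By Lemma 9,
$$|f_x-f_{x'}|\le Cr^2\sigma(r)\qquad\text{in }B_{2r}(\bar x).$$

Let $p_x$ be the second-order Taylor polynomial of $f_x$ at $\bar x$. Since $r\le C\sigma(r)$, the same bound holds for $p_x-p_{x'}$. Equivalence of norms on polynomials gives
$$|D^i(p_x-p_{x'})(\bar x)|\le C|\bar x-\bar x'|^{2-i}\,\sigma(|\bar x-\bar x'|),\qquad i=0,1,2.$$

Whitney's extension theorem with a concave modulus [G] states that a bounded family of 2-jets satisfying these inequalities is the family of jets of a $C^{2,\sigma}$ map. (The jets first extend to the closure of the base set by uniform continuity.) We obtain a $C^{2,\sigma}$ map $f:\ker A_{x_0}\to(\ker A_{x_0})^\perp$ with $f(\bar x)=\tilde x$ for all $x\in\Sigma'$. Its graph is $k$-dimensional and contains $\Sigma'$. ∎
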